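\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Sylvester's sequence bounds the periods and moduli\\ of Calabi-Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the transcendental part of the middle cohomology of a projective $n$-fold with canonical singularities and trivial canonical class has rank at most $s_{n+c}$. Here $s_n$ is Sylvester's sequence and $c$ is an effectively computable absolute constant. The same bound holds for the number of moduli of a smooth Calabi-Yau $n$-fold. The examples of Esser, Totaro, and Wang and of Singh show that both bounds are optimal up to the value of $c$.
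\end{abstract}

\section{Introduction}

All varieties in this paper are complex. By a \emph{Calabi-Yau} variety we mean a normal projective variety $X$ with $K_X\sim_\Q 0$. Sylvester's sequence $2,3,7,43,\dots$ is given by $s_0=2$ and $s_{n+1}=s_0\cdots s_n+1$.

Singh \cite{Si} constructed smooth Calabi-Yau $n$-folds $W^{(n)}$ by crepantly resolving hypersurfaces of Esser, Totaro, and Wang \cite{ETW}. Their Betti numbers grow doubly exponentially, and he conjectured that no smooth Calabi-Yau $n$-fold has a larger sum of Betti numbers. We ask whether doubly exponential growth really is the fastest possible.

For a smooth projective $n$-fold $Y$, let $T(Y)\subseteq H^n(Y,\Q)$ be the smallest Hodge substructure whose complexification contains $H^{n,0}(Y)$. Put $r(Y)=\dim T(Y)$. This is a birational invariant, so it makes sense for singular varieties too.

\begin{theorem}\label{main}
There is an effectively computable absolute constant $c$ such that
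\[ r(X)\le s_{n+c} \]
for every $n$ and every projective $n$-fold $X$ with canonical singularities and $K_X\sim0$.
\end{theorem}

An automorphism of $W^{(n)}$ multiplies the top form by a root of unity of order $m=(s_n-1)(2s_n-3)$. Hence $r(W^{(n)})\ge\varphi(m)\ge s_n-1$, and Theorem \ref{main} is optimal up to the value of $c$. In low dimensions $T$ accounts for the following share of the cohomology.
\begin{center}
\begin{tabular}{c|c|c}
$n$ & lower bound $\varphi(m)$ for $r(W^{(n)})$ & $\sum_i b_i(W^{(n)})$\\ \hline
1&2&4\\ 2&20&24\\ 3&984&1008\\ 4&1729728&1820448
\end{tabular}
\end{center}

Our second result concerns deformations.

\begin{theorem}\label{moduli}
After increasing $c$, every smooth projective Calabi-Yau $n$-fold $X$ satisfies $h^1(X,T_X)\le s_{n+c}$. On the other hand, $h^1(W^{(n)},T_{W^{(n)}})\ge 2s_n-5$ for $n\ge3$.
\end{theorem}

The closest earlier result is due to Hu, Liu, and Shen \cite[Theorem 1.1, Corollary 1.4]{HLS}, following OpenAI \cite{OAI}. They proved that $r(X)$ and $h^1(X,T_X)$ are bounded in each dimension. Their proof uses Birkar's boundedness theorems and gives no rate of growth. Xu \cite{Xu} bounds all Betti numbers in dimensions at most four. For volumes of $\eps$-lc Fano varieties, Bie, Du, and Yu \cite{BDY} found the sharp exponent $2^n-n-1$ of $1/\eps$, with an unspecified constant in each dimension.

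As in \cite{HLS}, a bound for $r$ bounds the index. We record the consequence for comparison with the value $(s_n-1)(2s_n-3)$ conjectured in \cite{ETW}.

\begin{corollary}\label{index}
After increasing $c$, every klt Calabi-Yau pair of dimension $n$ with standard coefficients has index at most $s_{n+c}$.
\end{corollary}

We do not prove the conjectures of \cite{ETW,Si} themselves. Our bounds match the examples only up to a fixed power, and we do not bound cohomology supported on subvarieties, such as the Picard number.

We now describe the strategy. The first step is an inequality
\[ r(Y)\le C_n\vol(K_Y+L) \]
for divisors $L$ with Seshadri constant at least one, where $\log C_n$ is polynomial in $n$. The idea of applying the Hodge-Riemann relations to the blow-up of the diagonal comes from \cite{OAI,HLS}. We need both the linear dependence on the volume and the small constant.

The second step constructs $L$ along a tower of fibrations. As in \cite{OAI,HLS}, each stage uses a fibration that cannot be refined, and a count of sections based on the Campana-P\u aun theorem. The cost of a stage depends on how small an integral divisor on its fibre can be. We bound this by the monodromy of a pencil, and hence by $r$ for the members of the pencil. These have smaller dimension, so the argument is inductive, and the resulting recursion has the same shape as Sylvester's. We use the recent good minimal model theorem (Theorem \ref{gmm}), but no boundedness theorem.

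The sections are arranged as follows.
\begin{itemize}
\item Section 2 fixes notation and states the results we quote.
\item Section 3 collects tools for fibrations whose fibres have Kodaira dimension zero.
\item Section 4 bounds $r$ by a volume.
\item Section 5 constructs divisors of small volume.
\item Section 6 proves the results stated above.
\end{itemize}

\section{Notation and background}

Unless we say otherwise, varieties are smooth and projective, and divisors are $\Q$-divisors. We write $D\preceq D'$ if $D'-D$ is pseudoeffective. A \emph{polarization} is a big semiample divisor, and a \emph{fibration} is a surjective morphism with connected fibres.

We often replace varieties by higher birational models. Divisors are then pulled back, except that $K_Y$ always denotes the canonical divisor of the current model. For $t\ge0$, this does not change the sections of divisible multiples of $tK_Y+D$. In Sections 2--5, multiples $mD$ are taken with $m$ large and divisible.

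\subsection{Sylvester's sequence}

In a statement about $n$-folds, $x\lesssim y$ means that $x\le 2^{(n+1)^C}y$ for an absolute constant $C$. A product of $n$ such factors is again of this form. Every such $C$ below can be computed from the proof.

Fix a positive integer $\gamma$. No implied constant will depend on $\gamma$, and we choose $\gamma$ in Section \ref{small}. Define a variant of Sylvester's sequence by $a_0=\sigma_0=1$ and
\[ a_n=\sigma_0\cdots\sigma_{n-1},\qquad
\sigma_n=2^{(n+1)^\gamma}a_n\lceil\log_2(2a_n)\rceil\qquad(n\ge1). \]
The numbers $x_n=\log_2a_n$ satisfy $x_{n+1}\le2x_n+(n+1)^\gamma+\log_2(x_n+2)$. This gives $x_n=O(3^n)$, so the last term is $O(n)$. Dividing by $2^{n+1}$ and summing yields
\begin{equation}\label{growth}
\log_2a_n=O(2^n).
\end{equation}
Since $s_n>2^{2^{n-1}}$, a bound $2^{O(2^n)}$ is the same as a bound $s_{n+O(1)}$.

\subsection{Minimal models and positivity}

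The following theorem is due to OpenAI and to Hu, Ji, and Liu; see \cite[\S1]{HLS} and the references given there.

\begin{theorem}\label{gmm}
A projective klt pair $(Y,\Delta)$ with $K_Y+\Delta$ pseudoeffective has a good minimal model.
\end{theorem}

By \cite[\S2]{HX}, it follows that relative good minimal models exist too, and that they are reached by a minimal model program with scaling.

\begin{lemma}\label{extend}
Let $(Y,\Delta)$ be a projective klt pair, where $Y$ may be singular. Let $g:Y\to S$ be a fibration with very general fibre $F$, and let $H$ be a divisor on $S$ with $K_S+H$ big. Then
\[ H^0(Y,m(K_Y+\Delta+g^*H))\longrightarrow H^0(F,m(K_F+\Delta|_F)) \]
is surjective.
\end{lemma}
\begin{proof}
Flatten $g$ and resolve, so that all divisors with image of codimension at least two in the base are exceptional over the original $Y$. The divisor $K_S+H$ remains big. Choose $l$ so that the sections of $l(K_F+\Delta|_F)$ generate the section ring of that divisor \cite{BCHM}.

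The sheaf $g_*\OO(l(K_{Y/S}+\Delta))$ is weakly positive \cite[Theorem 1.1]{Fu}. So for some $a$, its $a$-th reflexive symmetric power twisted by $al(K_S+H)$ is generically generated. This extends all products of $a$ sections from $F$. The only possible poles are exceptional over the original $Y$, and disappear on pushing forward.
\end{proof}

\begin{lemma}\label{cp}
Suppose $K_Y$ is pseudoeffective, and let $\mathcal Q$ be a torsion-free quotient of $\Omega_Y$. Then $c_1(\mathcal Q)$ is pseudoeffective, and every subsheaf $\mathcal N\subseteq(\Sym^i\mathcal Q)^{**}$ satisfies $c_1(\mathcal N)\preceq i\,\rk(\mathcal N)\,c_1(\mathcal Q)$.
\end{lemma}
\begin{proof}
Torsion-free quotients of tensor powers of $\Omega_Y$ have pseudoeffective determinant \cite[Theorem 1.3]{CP}. In codimension one, $\mathcal Q^*\otimes\det\mathcal Q$ is an exterior power of $\mathcal Q$. So a tensor power of $\Omega_Y$ maps generically onto $\mathcal N^*\otimes(\det\mathcal Q)^i$.
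\end{proof}

We use the following asymptotic form of Langer's bound \cite[Theorem 3.3]{La}.

\begin{theorem}\label{langer}
Let $A$ be ample on a $b$-fold $S$, and let $C>0$. Let $\mathcal V_m$ be torsion-free sheaves whose ranks are bounded by a polynomial in $m$. Suppose that $c_1(\mathcal N)\cdot A^{b-1}\le Cm\,\rk(\mathcal N)A^b$ for all subsheaves $\mathcal N\subseteq\mathcal V_m$. Then, with an error term uniform in $\mathcal V_m$,
\[ h^0(\mathcal V_m)\le\rk(\mathcal V_m)\,(C^b+o(1))\,A^bm^b/b!. \]
\end{theorem}

\subsection{Seshadri constants}

Let $D$ be big on a $p$-fold $Z$. Its Seshadri constant $\eps(D)$ is the supremum of $l/m$ such that $|mD|$ generates $l$-jets at a general point. If $D$ is nef, this is the infimum of $D\cdot C/\operatorname{mult}_xC$ over curves through a very general point $x$. We have $\eps(D)^p\le\vol(D)$, and $\eps(D)\ge1$ if $D$ is integral and $|D|$ is free.

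The determinant of the bundle of $l$-jets of $mD$ is a positive multiple of $mD+\frac l{p+1}K_Z$. Therefore
\begin{equation}\label{adj}
\eps(D)\ge1\quad\Longrightarrow\quad K_Z+(p+2)D\text{ is big}.
\end{equation}

The next lemma adapts an argument of K\"uchle \cite{Ku}.

\begin{lemma}\label{points}
Let $L$ be nef and big on a $p$-fold, with $\eps(L)\ge2$. Let $0<t\le1$ be rational, and suppose $1+(N+2^p)t^p<L^p$. Then $L-E_0-t(E_1+\dots+E_N)$ is nef on the blow-up at very general points $y_0,\dots,y_N$.
\end{lemma}
\begin{proof}
Let a curve $C$ have multiplicity $m_i$ at $y_i$. Renumber so that $m_1\ge\dots\ge m_k>0$ and $m_i=0$ for $i>k$. If $k\le1$, use $L\cdot C\ge2\max(m_0,m_1)$.

Otherwise put $t'=tk/(k-1)$, so that $(k-1)t'^p\le(k+2^p)t^p$. Counting conditions gives an effective divisor $\Q$-linearly equivalent to $L$, with multiplicity at least $1$ at $y_0$ and at least $t'$ at $y_1,\dots,y_{k-1}$. It can be chosen independently of $y_k$. It then misses $y_k$, and so does not contain $C$. Hence $L\cdot C\ge m_0+t'\sum_{i=1}^{k-1}m_i\ge m_0+t\sum_{i=1}^km_i$.
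\end{proof}

Let $P$ be a polarization on $Z$ and $x$ a very general point. Let $B_t(x)$ be the common zero locus of all sections of all $mP$ that vanish to order at least $tm$ at $x$. The \emph{successive minima} of $P$ are
\[ e_j=\inf\{t:\dim_xB_t(x)\ge j\},\qquad e_1\le\dots\le e_p. \]
They do not depend on the model. We use the following facts from Ambro and Ito \cite{AI}, who number the minima in the opposite order. Fact (ii) is the differentiation lemma of \cite{EKL}.
\begin{enumerate}
\item[(i)] We have $e_1=\eps(P)$ and $P^p\le p!\,e_1\cdots e_p$. No nonzero section of $mP$ vanishes at $x$ to order greater than $me_p$.
\item[(ii)] Let $V$ be a component of $B_t(x)$ through $x$. A section of $mP$ with order at least $t'm$ at $x$ has order at least $(t'-t)m$ along $V$.
\end{enumerate}
A gap between minima produces a fibration, by a familiar argument (compare \cite{HK}).

\begin{lemma}\label{gap}
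Suppose $e_j<t<e_{j+1}/2$. Then $B_t(x)$ has a single component $V(x)$ through $x$. The $V(x)$ are independent of $t$, and are the fibres of a rational fibration of relative dimension $j$. Moreover, $V(x)$ is a component of $B_{t'}(x)$ for $t\le t'<e_{j+1}$.
\end{lemma}
\begin{proof}
Choose a $j$-dimensional component $V$ of $B_t(x)$ through $x$. For dimension reasons it is a component of each $B_{t'}(x)$. Take $t'>2t$ and a very general $y\in V$, which is also very general in $Z$. By (ii), $B_t(y)\subseteq B_{t'}(x)$, and the latter agrees with $V$ near $y$. So the germ of $B_t(y)$ at $y$ is $V$. This proves uniqueness at very general points and gives $V(y)=V(x)$. The map $x\mapsto[V(x)]$ to the Chow variety is the required fibration.
\end{proof}

We call these the \emph{gap fibrations} of $P$.

\section{Background on Calabi-Yau fibrations}

From now on $Y$ is an $n$-fold with a nonzero holomorphic $n$-form $\xi$, and $K=\dv\xi\ge0$. The restriction of $K$ to a general fibre of any fibration is again an effective canonical divisor.

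\begin{definition}
A fibration $f:Y\to Z$ is \emph{Calabi-Yau} if its general fibre has Kodaira dimension zero. We allow $Z$ to be $Y$ or a point. A divisor on $Y$ is \emph{basic} for $f$ if its horizontal part is effective and supported on $K$.
\end{definition}

Fix such an $f$ and let $p=\dim Z$. If $D$ is basic, the sections of $mD$ are rational functions that are constant on general fibres. So they form a linear series on $Z$. We define $\eps(D)$ using jets on $Z$, and put
\[ v(D)=v_Z(D)=\limsup_m\ p!\,h^0(mD)/m^p. \]
Both quantities are unchanged by $\Q$-linear equivalence between basic divisors, and neither decreases when an effective basic divisor is added. If $Z$ is a point, then $v(K)=1$.

Suppose $p\ge1$ and $D=K+\Delta$, where $(Y,\Delta)$ is klt, $\Delta$ is basic, and $v(D)>0$. We call such a $D$ \emph{adjoint}. Its Iitaka fibration is $f$. On a good minimal model $Y^{\min}$ of $(Y,\Delta)$, it becomes the pullback of an ample divisor $P$ on a normal model of $Z$. So on higher models, $D$ is equivalent to $f^*P$ plus an effective divisor exceptional over $Y^{\min}$. We call the polarization $P$ the \emph{moving part} of $D$. It satisfies $P^p=v(D)$ and $\eps(P)=\eps(D)$. Adding the pullback of a semiample divisor on $Z$ keeps $D$ adjoint, as we may choose a general representative.

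\begin{lemma}\label{test}
Let $D$ be adjoint with moving part $P$, and let $\delta>0$. On suitable models there are an ample $A\preceq2P$ on $Z$ and a product $\zeta$ of $n-1$ nef classes on $Y$ such that
\[ v(D)\le A^p\le(1+\delta)v(D),\qquad D\cdot\zeta\le(1+\delta)A^p, \]
and $f^*\beta\cdot\zeta=\beta\cdot A^{p-1}$ for every divisor $\beta$ on any higher model of $Z$.
\end{lemma}
\begin{proof}
Let $\Theta$ be the pullback of an ample divisor on $Y^{\min}$. Let $\zeta$ be $f^*A^{p-1}\cdot\Theta^{n-p}$ divided by the degree of $\Theta$ on a general fibre. For $A=P$ we would have $D\cdot\zeta=P^p$. Take $A$ to be $P$ plus a small ample divisor.
\end{proof}

\begin{lemma}\label{effective}
If $t\ge0$, the divisor $tK+f^*G$ is pseudoeffective, and $G'$ is big on $Z$, then $tK+f^*(G+G')$ is $\Q$-linearly equivalent to an effective divisor.
\end{lemma}
\begin{proof}
Pass to a good minimal model of $Y$ over $Z$. This changes neither the hypothesis nor the conclusion. Now $K$ is the pullback of a divisor $K'$ on a normal model $Z'\to Z$. Then $tK'+G$ is pseudoeffective, so $tK'+G+G'$ is big.
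\end{proof}

\begin{lemma}\label{lift}
Let $Z\to S$ be a fibration with $b=\dim S\ge1$, and let $g:Y\to S$ be the composite, with very general fibre $F$. Let $(Y,\Delta)$ be klt with $\Delta$ basic, and let $H$ be a polarization on $S$ with $\eps(H)\ge1$. Then $D=K+\Delta+(b+3)g^*H$ satisfies $v(D)\ge v(D|_F)H^b$. If $p>b$, it also satisfies $\eps(D)\ge\min(1,\eps(D|_F))$.
\end{lemma}
\begin{proof}
By \eqref{adj} and Lemma \ref{extend}, all sections of $mD|_F$ extend to sections of $m(D-g^*H)$. Multiply them by the sections of $mH$.
\end{proof}

\begin{lemma}\label{jets}
Let $P$ be a nef and big divisor on $Z$ such that $f^*P$ has simple normal crossing support. Suppose $P-(p+2)\sum E_i$ is nef on the blow-up at some general points $z_i$. Then $|K+\lceil f^*P\rceil|$ generates $1$-jets at all the $z_i$ simultaneously.
\end{lemma}
\begin{proof}
Pull back $f$ to the blow-up. The divisor $P'=P-(p+1)\sum E_i$ is nef and big. The new canonical divisor plus $\lceil f^*P'\rceil$ is the pullback of $K+\lceil f^*P\rceil$ minus $2\sum f^*E_i$. Its direct image has rank one, and has no $H^1$ by Koll\'ar's vanishing theorem \cite[Theorem 10.19]{Ko}.
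\end{proof}

The last lemma bounds a denominator by monodromy, in the manner of Fujino and Mori \cite{FM}. We use the inequality
\begin{equation}\label{phi}
q\le\varphi(q)(2+\log_2\varphi(q)).
\end{equation}
It holds because $q/\varphi(q)\le k+1$ and $\varphi(q)\ge2^{k-1}$ when $q$ has $k$ distinct prime factors.

\begin{lemma}\label{monodromy}
Let $h:Y\to\PP^1$ be nonconstant. Let $R$ be the sum of $r(G)$ over the components $G$ of a very general fibre, where $r(\mathrm{point})=1$. Then every prime divisor $E$ on $Y$ satisfies
\[ \ord_Eh\le R(2+\log_2R)(1+\ord_EK). \]
\end{lemma}
\begin{proof}
We may assume that $K+h^*0$ has simple normal crossing support. Let $\ell>0$ be the minimum of $(1+\ord_EK)/\ord_Eh$ over the components $E$ of $h^*0$. Integration in monomial charts shows that the $L^2$ norm of $\xi/dh$ on $h^{-1}(t)$ is $|t|^{\ell-1}$, up to powers of $|\log|t||$, as $t\to0$ (see \cite{BJ}).

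Trivialize cohomology on the universal cover of a punctured disc. Let $\Lambda$ be the smallest rational subspace whose complexification contains all the classes $[\xi/dh]_t$. It is invariant under monodromy. There are only countably many rational subspaces, so $\Lambda$ is already the smallest one containing the class at a very general $t$. Thus $\dim\Lambda\le R$.

By regularity of the Gauss-Manin connection, $[\xi/dh]_t$ is a convergent sum of terms $t^a(\log t)^k\lambda_{a,k}$, where $e^{2\pi ia}$ is an eigenvalue of monodromy on $\Lambda$. On a sector, the Hodge norm and a flat norm agree up to powers of $|\log|t||$ \cite{Sch}. So $e^{2\pi i\ell}$ is an eigenvalue. The denominator $q$ of $\ell$ therefore satisfies $\varphi(q)\le R$. Now use $\ell\ge1/q$ and \eqref{phi}.
\end{proof}

\section{Diagonals}

\begin{theorem}\label{diag}
If $L$ is a polarization on $Y$ with $\eps(L)\ge1$, then $r(Y)\lesssim\vol(K+L)$.
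\end{theorem}

This is clear for curves, so let $n\ge2$. After doubling $L$ we may assume $\eps(L)\ge2$. Put $D=K+L$.

Apply Lemma \ref{points} with $t=1/3$ and with $N$ chosen so that $2\le L^n-Nt^n\le3$. After blowing up $N$ points, we obtain a nef divisor $L'=L-t\sum_{i\ge1}E_i$ with
\[ L'\preceq L,\qquad\eps(L')\ge1,\qquad L'^n\le3. \]
We will use $D$ on the first factor of $Y\times Y$ and $L'$ on the second. This asymmetry is what makes the bound linear.

Choose $A$ by Lemma \ref{test}, with $Z=Y$ and $\delta$ very small, so that $\zeta=A^{n-1}$. Put $V=A^n$. Let $B$ be the blow-up of $Y\times Y$ along the diagonal, with exceptional divisor $E$. Subscripts $1$ and $2$ denote pullback from the factors. For $U\subseteq Y$ open, let $B_U$ be the preimage of $U\times U$. A closed subset of $B$ misses some nonempty $B_U$ exactly when none of its components dominates both factors.

\subsection{A linear system along the diagonal}

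Put $\nu=1/(4n)$ and $\lambda=4n\nu^{-n}$. Note that $\lambda\lesssim1$.

\begin{lemma}\label{siegel}
There is an effective $\Psi\sim_\Q2n\lambda D_1+2nL'_2-nE$ such that $(B,\Psi)$ is klt on some nonempty $B_U$.
\end{lemma}
\begin{proof}
Let $N=\lambda D_1+L_2'-\frac12E$. The codimension of $H^0(mN)$ in $H^0(m\lambda D)\otimes H^0(mL')$ is at most
\[ \sum_{i<m/2}h^0\big(\Sym^i\Omega_Y\otimes\OO(m\lambda D+mL')\big). \]
By Lemma \ref{cp}, subsheaves of these bundles have $c_1/\rk\preceq m(\lambda+1)D$. Their ranks add up to $(2^{-n}+o(1))m^n/n!$. So Theorem \ref{langer} bounds the sum by
\[ h^0(m\lambda D)\,(\theta+o(1))\,m^n/n!,\qquad\theta=2^{-n}(1+1/\lambda)^n(1+\delta)^{n+1}. \]
For $\delta$ small, we have $\theta<2^{-n}+\nu^n$.

Let $x$ be very general, and let $B_x$ be the fibre of the first projection. It is the blow-up of $Y$ at $x$. Let $W_m$ be the restriction of $H^0(mN)$ to $B_x$. The sections of $mN$ generate a subsheaf of $H^0(mL')\otimes\OO_Y(m\lambda D)$ of rank $\dim W_m$. A general linear projection embeds it in a sum of $\dim W_m$ copies of $\OO_Y(m\lambda D)$. Thus $h^0(mN)\le h^0(m\lambda D)\dim W_m$, and
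\begin{equation}\label{rank}
\dim W_m\ge(L'^n-\theta-o(1))\,m^n/n!.
\end{equation}

Let $U_0$ be a nonempty open set on which $L'$ has Seshadri constant at least $1/2$. Let $z\in B_x$ lie over $U_0$. Then $L'-\frac12E-\nu E_z$ is nef on the blow-up of $B_x$ at $z$. For $z\notin E$, this follows by averaging $L'-E$ and $L'-2\nu E_z$. For $z\in E$, use $\operatorname{mult}_zC\le E\cdot C$ for curves $C\not\subseteq E$, and $\nu\le1/2$ for curves in $E$.

The volume of this nef divisor is $L'^n-2^{-n}-\nu^n$. By \eqref{rank}, some member of $W_m$ therefore has multiplicity less than $\nu m$ at $z$.

Consider the open set of points of $B$ at which some member of some $|mN|$ has multiplicity less than $\nu m$. We have shown that its complement has no component dominating both factors. So it contains some $B_U$, and by noetherianity one $m$ works on all of $B_U$. By Bertini's theorem, $2n/m$ times a general member of $|mN|$ has multiplicity less than $1$ everywhere on $B_U$ for $m$ large. Take this divisor as $\Psi$.
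\end{proof}

\begin{lemma}\label{free}
Let $G=K_1+2n\lambda D_1+(2n+1)L'_2$. Then $|m(G-E)|$ is free on some nonempty $B_U$.
\end{lemma}
\begin{proof}
Take a log resolution of $(B,\Psi)$. From its crepant boundary, keep only the components that have positive coefficient and whose centres meet $B_U$. Pass to the log canonical model over $B$, and then to a small $\Q$-factorialization \cite{BCHM}. We obtain a klt pair $(B',\Theta)$ that agrees with $(B,\Psi)$ over $B_U$, and whose boundary pushes forward to a divisor at most $\Psi$.

Let $B'_y$ be a very general fibre of the second projection. Since $Y$ is not uniruled, $y$ lies on no rational curve. Call a point of $B'_y$ \emph{good} if it lies over a point of $U$ that is on no rational curve of $Y$. All points of $E_y\cong\PP^{n-1}$ are good.

The divisor $K_{B'_y}+\Theta|_{B'_y}$ is pseudoeffective and has degree $1$ on lines in $E_y$. Run its minimal model program, starting from a small $\Q$-factorialization. We claim that each step is an isomorphism near all good points. Suppose this holds for the previous steps. The next exceptional locus is covered by contracted rational curves \cite{Ka}. Such a curve cannot lie in $E_y$, as it has negative degree. If it contained a good point, it would therefore give a rational curve in $Y$ through the image of that point. This proves the claim. By Theorem \ref{gmm}, the system $|m(K_{B'_y}+\Theta|_{B'_y})|$ is free at all good points.

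Apply Lemma \ref{extend} to the second projection with $H=L'-K$, and push forward to $B$. Since $K_B+\Psi+L'_2-K_2\sim_\Q G-E$, the system $|m(G-E)|$ is free at the good points of very general fibres. So no component of its base locus dominates both factors.
\end{proof}

\subsection{Two scales}

On a compact K\"ahler manifold $(M,\omega)$, let $\|u\|$ be the $L^2$ norm of the harmonic representative of a class $u$. Suppose $\dim M=2n$. We quote three facts from \cite[Lemma 2.7(i), (iii), and formula (3)]{HLS}.
\begin{enumerate}
\item[(a)] A real class $u$ of type $(n,n)$ satisfies $\|u\|^2\le(-1)^nu^2+\|\omega\cdot u\|^2$.
\item[(b)] Let $\eta$ be the pullback, under a surjection onto an $n$-fold, of a K\"ahler form with top self-intersection $V$. Suppose $R\ge1$ and $\omega-R\eta$ is K\"ahler. If a real $(1,1)$-class $e$ has squared norm at most $k$ on general fibres, then $\|e\cdot\eta^n\|^2\le\frac{(2n)!}{n!}kVR^{-n}$.
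\item[(c)] On such a fibre,
$\|e\|^2=-\dfrac{e^2\omega^{n-2}}{(n-2)!}+\dfrac{n(e\,\omega^{n-1})^2}{(n-1)!\,\omega^n}$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{diag}]
Shrink $U$ so that $|m(G-E)|$ and $|mG|$ are both free on $B_U$. Resolve them by a projective morphism $M\to B$ that is an isomorphism over $B_U$. Let $mP$ and $mQ$ be their respective free parts. Then $Q-P$ is represented by an effective divisor that equals $E$ on $B_U$. The nef classes $P$, $Q$, and $A_1$ are all $\preceq G$. So each of their top intersection numbers is at most $\vol(G)\lesssim V$.

Write $r=r(Y)$. Let $\tau$ be the component of the class of the diagonal in $T(Y)\otimes T(Y)$, pulled back to $M$. It is real of type $(n,n)$. Both $\tau^2$ and the degree of $\tau$ on the diagonal equal $(-1)^nr$.

By minimality, $T(Y)$ is killed by every morphism of Hodge structures that kills $H^{n,0}$. Hence $\tau$ annihilates divisor classes pulled back from either factor. It also annihilates all divisors that fail to dominate one of the factors. It follows that
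\begin{equation}\label{tau}
Q\cdot\tau=A_1\cdot\tau=0,\qquad P\cdot\tau=-E\cdot\tau=\pm\frac rV\,E\cdot A_1^n,\qquad|P^n\cdot\tau|=r.
\end{equation}

Let $\eta$ be the pullback by the first projection of a K\"ahler form in $A$. Let $\alpha$ be a smooth semipositive form in $P$. Fix $0<t\le1$, to be chosen below, and put $R=t^{-n}$. Choose a neighbourhood $\mathcal U$ of the support of $Q-P$ so small that
\[ \int_{\mathcal U}\alpha^n\wedge\eta^n\le V/R. \]
There is a smooth semipositive form $\beta$ in $Q$ that equals $\alpha$ outside $\mathcal U$. Indeed, write the current $\alpha+[Q-P]$ as $\beta_0+dd^c\phi$ with $\beta_0$ smooth and semipositive, and replace $\phi$ by its regularized maximum with a very negative constant. We use the form
\[ \omega=\beta+t\alpha+R\eta. \]
To make $\omega-R\eta$ K\"ahler, add a small K\"ahler form whose class is a combination of pulled back and exceptional divisors. We let this term tend to zero at the end, and omit it from the notation.

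If $0\le\alpha\le\omega/u$ at a point, diagonalizing $\alpha$ gives $|\alpha^n|^2\omega^{2n}\lesssim u^{-n}\alpha^n\wedge\omega^n$. We may take $u=1$ outside $\mathcal U$ and $u=t$ inside. Since $\eta^{n+1}=0$, expansion in powers of $R$ gives
\[ \int_M\alpha^n\wedge\omega^n\lesssim R^nV,\qquad\int_{\mathcal U}\alpha^n\wedge\omega^n\lesssim R^{n-1}V. \]
Therefore
\begin{equation}\label{normP}
\|P^n\|^2\lesssim R^nV+t^{-n}R^{n-1}V=2R^nV.
\end{equation}

On a general fibre of the first projection, $E$ restricts to a $\PP^{n-1}$ on which $\omega$ has degree $t$. On that fibre we also have $\omega^n\ge Q^n\ge Q\cdot P^{n-1}\ge E\cdot P^{n-1}=1$. By (c), the squared norm of $E$ on the fibre is $\lesssim t^{n-2}$. So (b) and \eqref{tau} give
\[ \|\omega\cdot\tau\|^2\lesssim\frac{t^nr^2}{R^nV}. \]
Combining this with (a) and \eqref{normP}, we find
\[ r^2\le\|P^n\|^2\,\|\tau\|^2\le C\,(R^nVr+t^nr^2), \]
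where $1\le C\lesssim1$ does not depend on $t$. Take $t^n=1/(2C)$. Then $r\le(2C)^{n+1}V\lesssim\vol(D)$.
\end{proof}

\section{Towers}

Our aim is the following statement.

\begin{proposition}\label{tower}
Let $g:Y\to S$ be a Calabi-Yau fibration of relative dimension $d$. Let $H$ be a polarization on $S$ with $\eps(H)\ge1$, or let $H=0$ if $S$ is a point. Then some model of $Y$ has a polarization $L$ with $\eps(L)\ge1$ and
\[ r(Y)\lesssim\vol(K+L)\lesssim a_d\,\sigma_d^{\,n-d}\,v_S(K+g^*H). \]
\end{proposition}

The first inequality is Theorem \ref{diag}. We prove the second together with a statement about small adjoint divisors.

Let $f:Y\to Z$ be a Calabi-Yau fibration of relative dimension $d$, with $p=\dim Z\ge1$. Put
\[ k_j=\sigma_{d+j}/\sigma_d,\qquad\Pi=k_1\cdots k_{p-1}. \]
Thus $k_0=1$ and $k_{j+1}\ge2k_j$.

\begin{definition}
An adjoint divisor is \emph{tame} if the following holds for every gap fibration $Z\dashrightarrow S'$ of its moving part: the general fibre of $Y\dashrightarrow S'$ has Kodaira dimension $\dim Z-\dim S'$.
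\end{definition}

\begin{proposition}\label{rigid}
Let $D=K+\Delta$ be a tame adjoint divisor with $\eps(D)<1/k_p$. Suppose that $2\Delta$ is $\Q$-linearly equivalent to an integral basic divisor. Let $\Gamma\ge0$ be supported on the components of $D$ with coefficient at least $1/2$. Then $H^0(m(D+\Gamma))=H^0(mD)$.
\end{proposition}

If $\kappa(Y)=p$, then $K$ is a tame adjoint divisor, and the conclusion fails for $\Gamma=K$. So Proposition \ref{rigid} implies that
\begin{equation}\label{canon}
\kappa(Y)=p\quad\Longrightarrow\quad\eps(K)\ge1/k_p.
\end{equation}

We argue by induction on $n$, and assume both propositions in smaller dimensions. The bound on $r$ in dimension zero is trivial. We prove Proposition \ref{rigid} first.

\subsection{Successive minima}

\begin{lemma}\label{minima}
Let $D=K+\Delta$ be a tame adjoint divisor with $\eps(D)\le1/k_p$. Then the successive minima of its moving part $P$ satisfy $e_{j+1}\le4pk_je_1$. In particular,
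\[ v(D)\lesssim\Pi\,\eps(D)^p\qquad\text{and}\qquad e_p\le4p. \]
\end{lemma}
\begin{proof}
Use induction on $j$, the case $j=0$ being trivial. If $e_{j+1}\le2e_j$, the claim follows from $k_j\ge2k_{j-1}$. Otherwise let $V=V(x)$ be a very general fibre of the gap fibration. Choose $e_j<t<e_{j+1}/2$ and $t'<e_{j+1}$ with $t'-t>e_{j+1}/2$.

Every curve $C$ through $x$ with $P\cdot C<t\operatorname{mult}_xC$ lies in $B_t(x)$, and hence in $V$. So $\eps(P|_V)=e_1$.

Work on $Y^{\min}$, where $K+\Delta\sim_\Q f^*P$. Let $W$ be the normalization of the main component of $f^{-1}(V)$. Near the generic point of $V$, the sections of $mP$ of order at least $t'm$ at $x$ cut out $V$. They vanish along $V$ to order at least $me_{j+1}/2$. Take an average of many general such sections, and scale it to its log canonical threshold at the generic point of $V$. This gives an effective $\Xi\sim_\Q uP$ with
\[ u\le2p/e_{j+1}, \]
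such that $W$ is the normalization of an lc centre of $(Y^{\min},\Delta+f^*\Xi)$. By subadjunction \cite[Theorem 1.1]{FH},
\[ (1+u)f^*P|_W\sim_\Q K_W+B_W+\pi_*J. \]
Here $B_W\ge0$, and $J$ is nef on a resolution $\pi:\widetilde W\to W$.

By tameness, $\kappa(\widetilde W)=j$. We have $\dim\widetilde W=d+j<n$, so \eqref{canon} applies. On suitable models, the moving part $P'$ of $K_{\widetilde W}$ is thus a polarization on $V$ with $\eps(P')\ge1/k_j$.

The divisor $(1+u)f^*P-f^*P'-J$ on $\widetilde W$ is equivalent to one with effective pushforward to $W$, and its negative is $\pi$-nef. By the negativity lemma it is equivalent to an effective divisor. Hence $P'\preceq(1+u)P|_V$. Intersecting with curves through a very general point gives
\[ (1+u)e_1\ge1/k_j. \]
Since $e_1\le1/k_p\le1/(2k_j)$, we get $ue_1\ge1/(2k_j)$. So $e_{j+1}\le4pk_je_1$.
\end{proof}

\subsection{Small divisors}\label{small}

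\begin{proof}[Proof of Proposition \ref{rigid}]
Let $E$ be a component of $D$ with coefficient at least $1/2$. It suffices to show that every effective divisor $\Q$-linearly equivalent to $D$ contains every such $E$. Indeed, suppose $h$ is a section of $m(D+\Gamma)$ but not of $mD$. Take the largest $s$ with $D+\frac sm\dv h\ge0$. Then $0<s<1$, and this divisor omits a component of $\Gamma$.

Suppose, then, that $E$ is not a fixed component of $|mD|$. Note that
\begin{equation}\label{coef}
\ord_ED\ge\tfrac12(1+\ord_EK).
\end{equation}
We will find a pencil of small degree with a member of very high multiplicity along $E$.

\emph{An integral linear system.} Choose an even integer $j$ with $4(p+2)<j\eps(D)\le4(p+2)+2$. Then $j>k_p$ and $j>2$. There is an integral basic $N\sim_\Q jD$, and $N-K$ is equivalent to an effective divisor. Lemma \ref{minima} gives $v(N)\lesssim\Pi$.

On suitable models, the functions in $H^0(mN)$ generate $\OO_Z(mP)$ for a divisor $P$ with $f^*P\le N$. This $P$ is a polarization with $\eps(P)>4(p+2)$ and $P^p=v(N)$.

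Apply Lemma \ref{points} to $L=P/(p+2)$ with $t=1$. Since $L^p\ge4^p$, there is an integer $q\ge L^p/4$ such that $P-(p+2)\sum E_i$ is nef on the blow-up at $q$ very general points. By Lemma \ref{jets}, $|K+\lceil f^*P\rceil|$ generates $1$-jets at these points. Its free part is pulled back from a free system on a model of $Z$. Let $M$ be a general member of that system. Then $M$ is big and
\[ M^p\ge q(p+1)-p\ge q,\qquad\text{so}\quad P^p\lesssim M^p. \]
Here we used the minimal degree bound for the image of $Z$.

Since $\lceil f^*P\rceil\le N$, the divisor $2P-M$ is equivalent to an effective divisor. Thus $P\cdot M^{p-1}\le2^{p-1}P^p\lesssim M^p$. By Siu's inequality \cite[Theorem 2.2.15]{Laz}, $lM-P$ is big for some integer $l\lesssim1$.

\emph{A pencil.} The effective divisor $jD$ is the sum of the fixed part of $N$ and the pullback of an effective divisor equivalent to $P$. The fixed part does not contain $E$. So there is an effective $\Xi\sim_\Q lM$ with $\ord_Ef^*\Xi\ge j\ord_ED$.

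Put $l'=l+p+2$. Apply Lemma \ref{jets} at one point to $l'M-\Xi\sim_\Q(p+2)M$. It gives a nonzero $h\in\C(Z)$ with
\[ \dv h+K+l'f^*M-\lfloor f^*\Xi\rfloor\ge0. \]
As $M$ is general, $f^*M$ does not contain $E$. By \eqref{coef},
\begin{equation}\label{order}
\ord_Eh\ge(j/2-1)(1+\ord_EK).
\end{equation}
In particular, $h$ is nonconstant. Its polar divisor is at most $K+l'f^*M$, on every higher model too.

\emph{Its members.} Make $h$ a morphism on $Z$. Let $g:Y\to S$ be its Stein factorization, and let $H$ be the polar divisor of $h$ on the curve $S$. A very general fibre of $h$ has $\deg H$ components $G$. Lemma \ref{lift} gives
\[ \deg(H)\,v\big((K+f^*M)|_G\big)\le v(K+f^*M+4g^*H)\le v\big((8l'+7)N\big)\lesssim\Pi. \]
Each $G$ has a Calabi-Yau fibration of relative dimension $d$ over a base of dimension $p-1$. If $p>1$, then $M$ restricts to a polarization on this base with Seshadri constant at least one. By Proposition \ref{tower} in dimension $n-1$,
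\[ R=\sum_Gr(G)\lesssim a_d\,\sigma_d^{\,p-1}\,\Pi=a_n/\sigma_d. \]
Lemma \ref{monodromy} and \eqref{order} now give
\[ \sigma_n/\sigma_d=k_p<j\lesssim a_n\log_2(2a_n)/\sigma_d. \]
The implied factor is $2^{(n+1)^C}$, where $C$ is independent of $n$ and $\gamma$. We fix $\gamma>C$ once and for all. The last inequality then contradicts the definition of $\sigma_n$.
\end{proof}

\subsection{Climbing the tower}

Consider fibrations $Y\xrightarrow{f}Z\to S$ with composite $g$. Suppose $f$ and $g$ are both Calabi-Yau, of relative dimensions $d$ and $d+p$, where $p\ge1$. Call this a \emph{stage} if there is no Calabi-Yau fibration of a model of $Y$ whose base has function field strictly between $\C(S)$ and $\C(Z)$.

Let $b=\dim S$, and let $F$ be a very general fibre of $g$. The numbers $k_j$ and $\Pi$ are now those of the Calabi-Yau fibration $f|_F$, whose base has dimension $p$. Since $\dim F\le n$, Proposition \ref{rigid} and Lemma \ref{minima} are available on $F$.

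\begin{lemma}\label{tame}
In a stage, an adjoint divisor on $F$ that is restricted from $Y$ is tame.
\end{lemma}
\begin{proof}
A gap fibration on the geometric generic fibre is canonically determined by the divisor. So it is Galois invariant, and comes from a factorization $Z\dashrightarrow S'\dashrightarrow S$ with $\dim S'>\dim S$. Let $Y\dashrightarrow Z'$ be the relative Iitaka fibration over $S'$. It is Calabi-Yau. It factors through $Z$, because ratios of pluricanonical forms are constant on the fibres of $f$. By the definition of a stage, $Z'$ is birational to $Z$. This is tameness.
\end{proof}

\begin{proposition}\label{step}
In a stage, let $H$ be as in Proposition \ref{tower}. Then some model of $Z$ has a polarization $L$ with $\eps(L)\ge1$ and
\[ v_Z(K+f^*L)\lesssim\Pi\,k_p^{\,b}\,v_S(K+g^*H). \]
\end{proposition}
\begin{proof}
Write $v_0=v_S(K+g^*H)$, and let $N$ be the pullback of a very ample divisor on $Z$.

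\emph{Subtracting the base.} Suppose $b\ge1$. Apply Lemma \ref{test} to $g$ and $K+g^*H$, with $\delta=1$. We obtain $A$ and $\zeta$, and we fix the model of $S$ on which $A$ is ample. For a divisor $\beta$ on any higher model of $S$, put $\deg\beta=\beta\cdot A^{b-1}$. Then
\[ A^b\le2v_0,\qquad K\cdot\zeta\le2A^b,\qquad\deg H\le2A^b. \]
For rational $t\ge0$, define
\[ \mu(t)=\sup\{\deg\beta:\ N+tK-g^*\beta\text{ is pseudoeffective on some model}\}. \]
This function is nonnegative and concave. Intersecting with $\zeta$ gives $\mu(t)\le N\cdot\zeta+2tA^b$. So there is a positive integer $t_0$ with
\begin{equation}\label{slope}
\mu(t_0+u)\le\mu(t_0)+3uA^b\qquad\text{for all }u\ge0.
\end{equation}
Choose $\beta$ nearly attaining $\mu(t_0)$, and multiply it by a rational number slightly less than $1$. By Lemma \ref{effective} we obtain
\[ 0\le\Psi_0\sim_\Q N+t_0K-g^*\beta,\qquad\deg\beta\ge\mu(t_0)-A^b. \]
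If $b=0$, simply take $t_0=1$, $\beta=0$, and any such $\Psi_0$. In either case we pass to a model on which $\Psi_0$ has simple normal crossing support.

\emph{Truncation.} Lower each coefficient of $\Psi_0$ that is at least $2$ by an integer, so that it lies in $[1,2)$. Call the result $2\Delta$. Then $(Y,\Delta)$ is klt.

The fibres of $f$ have Kodaira dimension zero, so $\Psi_0$ and $t_0K$ have the same $f$-horizontal part. Hence $\Delta$ is basic, and $2\Delta|_F$ is equivalent to an integral basic divisor. Since $\Delta$ has the same support as $\Psi_0$, the divisor $(K+\Delta)|_F$ is adjoint. It is tame by Lemma \ref{tame}.

We claim that $\eps((K+\Delta)|_F)\ge1/k_p$. If not, apply Proposition \ref{rigid} on $F$ with $\Gamma=(\Psi_0/2-\Delta)|_F$. It gives
\[ \eps((K+\Delta)|_F)=\eps((K+\Psi_0/2)|_F)\ge\tfrac12\eps(N|_F)\ge\tfrac12\ge1/k_p, \]
which is a contradiction.

Now consider $\eps((K+s\Delta)|_F)$ for $s=1,\frac12,\frac14,\dots$. Each term is at least half the previous one, because $K\ge0$. The terms tend to zero, since pushing forward to a good minimal model of $F$ shows that $v((K+s\Delta)|_F)=O(s^p)$. So for some $0<s\le1$, the divisor
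\[ D=K+s\Delta+(b+3)g^*H \]
satisfies $1/(2k_p)\le\eps(D|_F)\le1/k_p$. By Lemmas \ref{lift} and \ref{minima},
\begin{equation}\label{fibre}
\eps(D)\ge1/(2k_p),\qquad v(D|_F)\lesssim\Pi\,k_p^{-p}.
\end{equation}
Moreover, no nonzero section of $mD|_F$ vanishes to order greater than $4pm$ at a general point.

\emph{Counting sections.} We claim that
\begin{equation}\label{count}
v_Z(D)\lesssim v(D|_F)\,v_0.
\end{equation}
This is trivial if $b=0$. Otherwise let $\mathcal N$ be a nonzero subsheaf of $g_*\OO(mD)$. Let $\mathcal Q$ be $\Omega_{Y/S}$ modulo torsion. By \eqref{adj},
\[ c_1(\mathcal Q)\preceq K_{Y/S}\preceq K+(b+2)g^*H. \]

Remove the subset of $Y$, of codimension at least two, where the foliation by fibres of $g$ is singular. Also remove the preimage of the locus where $\mathcal N$ is not locally free. On what remains, $g^*\mathcal N$ injects into the bundle of $4pm$-jets of $mD$ along the leaves. So it has a filtration whose graded pieces embed in $\Sym^i\mathcal Q\otimes\OO(mD)$, with $i\le4pm$. Lemma \ref{cp} gives
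\[ \frac{g^*c_1(\mathcal N)}{m\rk\mathcal N}\preceq D+4p\,c_1(\mathcal Q)+E', \]
where $E'$ is a divisor whose image in $S$ has codimension at least two.

On a higher model, $E'$ is at most the pullback of an exceptional divisor on a blow-up of $S$. Such a divisor has degree zero. Using $\Delta\le\Psi_0$, we find a divisor $\beta'$ on a model of $S$ with $\deg\beta'=\deg c_1(\mathcal N)/(m\rk\mathcal N)$ and
\[ g^*\beta'\preceq s(N+t_0K-g^*\beta)+C_1K+C_2g^*H. \]
Here $C_1=1+4p$ and $C_2=b+3+4p(b+2)$. Divide by $s$ and use \eqref{slope}:
\[ \deg\beta+\frac{\deg\beta'-C_2\deg H}{s}\le\mu\Big(t_0+\frac{C_1}s\Big)\le\mu(t_0)+\frac{3C_1}sA^b. \]
By the choice of $\beta$, this gives $\deg\beta'\le(1+3C_1+2C_2)A^b$. The sheaf $g_*\OO(mD)$ has rank $h^0(F,mD|_F)$, so Theorem \ref{langer} proves \eqref{count}.

Finally, let $L$ be $2k_p$ times the moving part of $D$. By \eqref{fibre} and \eqref{count}, we have $\eps(L)\ge1$ and
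\[ v_Z(K+f^*L)\le v_Z((2k_p+1)D)\lesssim k_p^{\,p+b}\cdot\Pi\,k_p^{-p}\,v_0.\qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition \ref{tower}]
Choose a maximal chain $Y=Z_0\to Z_1\to\dots\to Z_l=S$ of bases of Calabi-Yau fibrations, with strictly decreasing dimensions. Each link is a stage. Apply Proposition \ref{step} repeatedly, starting from $S$.

Put $w(i)=a_i\sigma_i^{\,n-i}$. For a stage with relative dimensions $i$ and $i+p$, the factor in Proposition \ref{step} is
\[ \Pi\,k_p^{\,n-i-p}=w(i+p)/w(i). \]
These factors telescope to $w(d)/w(0)=a_d\sigma_d^{\,n-d}$, and there are at most $n$ stages.

The implied constants come only from Theorem \ref{diag}, the factor $4p$ in Lemma \ref{minima}, and the numerical constants in the proof of Proposition \ref{step}. They do not involve $\gamma$ or the implied constants in smaller dimensions. This justifies the choice of $\gamma$ in Section \ref{small}, and completes the induction.
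\end{proof}

\section{Counting periods and moduli}

\begin{proof}[Proof of Theorem \ref{main}]
A resolution $Y$ of $X$ has a nonzero top form and Kodaira dimension zero. Proposition \ref{tower}, with $S$ a point, gives $r(X)\lesssim a_n$. Now use \eqref{growth}.
\end{proof}

The remaining deductions are standard; compare \cite{HLS}.

\begin{proof}[Proof of Theorem \ref{moduli}]
The number $h^1(T_X)$ does not decrease under finite \'etale covers. By the Beauville-Bogomolov decomposition, we may assume that $X$ is the product of an abelian variety and simply connected manifolds $X_i$ with $K_{X_i}\sim0$ and $h^{2,0}(X_i)\le1$. Then $h^1(T_X)\le n^2+\sum_ih^1(T_{X_i})$.

By the Bogomolov-Tian-Todorov theorem, the deformations of $X_i$ preserving an ample class form a smooth germ of dimension at least $h^1(T_{X_i})-1$. Let $\Lambda$ be the smallest rational subspace of middle cohomology whose complexification contains the top forms of all these deformations. As in Lemma \ref{monodromy}, $\Lambda$ lies in $T$ for a very general deformation. So $\dim\Lambda\le s_{n+c}$.

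The space $\Lambda_\C$ contains the top form of $X_i$ and its first derivatives. These are linearly independent by the local Torelli theorem. Hence $h^1(T_{X_i})\le s_{n+c}$, and the upper bound follows after increasing $c$.

For the lower bound, recall from \cite{Si} that $W^{(n)}$ resolves the quasi-smooth weighted hypersurface
\[ x_0^{s_0}+\dots+x_{n-1}^{s_{n-1}}+x_n^{e-1}x_{n+1}+x_{n+1}^e=0,\qquad e=2s_n-2, \]
where $x_n$ and $x_{n+1}$ have weight one. This hypersurface has quotient singularities, so its cohomology injects into that of $W^{(n)}$. Its $H^{n-1,1}$ is the degree $e$ part of the Jacobian ring \cite{St}. Binary forms in $x_n,x_{n+1}$ span a subspace of dimension $e-3$ there. So $h^1(T_{W^{(n)}})=h^{n-1,1}(W^{(n)})\ge2s_n-5$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{index}]
Let $q$ be the index. The index-one cover $X'$ has canonical singularities and $K_{X'}\sim0$. A generator of its Galois group multiplies the top form by a primitive $q$-th root of unity \cite{ETW}. It acts on the rational vector space $T(X')$, so $\varphi(q)\le r(X')$. Apply Theorem \ref{main} and \eqref{phi}.
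\end{proof}

\end{document}
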